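\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{\bf Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\id}[1]{\langle #1\rangle}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Filt}{\operatorname{Filt}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title[Separative monoids and exchange rings]{Separative refinement monoids as monoids of projectives over exchange rings}
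\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Realisation Problem asks whether every countable conical refinement monoid with an order-unit is the monoid of finitely generated projective modules over some exchange (or von Neumann regular) ring. We solve the problem for exchange rings in the separative case: every such monoid that is separative is realised by a countable exchange algebra over any prescribed finite field. The proof shows that adjoining one exchange idempotent produces a $\Z$-graded monoid generated in degrees $-1$, $0$ and $1$, and constructs representations of this monoid that resemble those of a Cuntz--Pimsner ring.
\end{abstract}

\maketitle

\section{Introduction}

Exchange rings form a class that contains the von Neumann regular rings, the semiperfect rings and the unital $C^*$-algebras of real rank zero (see \cite{Nich,AGOP}). The direct sum decompositions of finitely generated projective modules over a ring $R$ are recorded by the commutative monoid $\V(R)$ of their isomorphism classes. This monoid is conical and has an order-unit, and by work of Bergman and Dicks \cite{Berg,BD} there are no other restrictions in general. If $R$ is an exchange ring, then $\V(R)$ also has the refinement property \cite[Corollary~1.3]{AGOP}. The \emph{Realisation Problem}, which goes back to Goodearl \cite{Good}, asks whether every countable conical refinement monoid with an order-unit is $\V(R)$ for some exchange ring, or even for some regular ring. See \cite{Ara} for a survey and \cite[Section~8]{Levels} for this formulation. For regular rings some bound on the cardinality is necessary, by a theorem of Wehrung \cite{Weh98}.

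Positive answers have been obtained one family at a time. They include the following:
\begin{enumerate}
\item[(i)] countable dimension monoids are realised by ultramatricial algebras (see \cite[Section~2]{Ara});
\item[(ii)] the monoids of row-finite graphs are realised by regular algebras \cite{AB};
\item[(iii)] finitely generated conical refinement monoids are realised by regular algebras \cite{ABP} (see \cite{ABCPV} for recent work in this direction);
\item[(iv)] certain explicit wild monoids, which are not direct limits of finitely generated refinement monoids, are realised by exchange algebras and, over countable fields, by regular algebras \cite{AG}.
\end{enumerate}
Each of these constructions starts from a structure theorem or an explicit presentation for the monoid. All the monoids involved are \emph{separative}, meaning that $2x=x+y=2y$ implies $x=y$. This is the cancellation law on which the structure theory of exchange rings in \cite{AGOP} is built.

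We show that, for exchange rings, separativity alone is enough. Our main result, Theorem~\ref{main}, says that \emph{every countable separative conical refinement monoid with an order-unit is $\V(E)$ for a countable exchange algebra $E$ over any given finite field}. It determines exactly which countable monoids come from separative exchange rings. We make no claim about non-separative monoids, and we do not show that $E$ can be chosen regular.

The closest earlier work is \cite{AG}, where an exchange algebra realising one wild monoid is obtained by universal localisation. We also localise, but we treat one element at a time. Given $a\in R$, let $S$ be obtained from $R$ by universally solving the exchange condition for $a$. The difficulty is that $S$ has many new projective modules, and each must be given a value in the monoid that we want to realise.

The way we organise them resembles an idea of Clark, Fletcher, Hazrat and Li \cite{CFHL}. They recognise a $\Z$-graded ring as a Cuntz--Pimsner ring, in the sense of \cite{CO}, from coefficients in degree $0$, generators in degrees $\pm1$, and the pairing between these generators. A homomorphism out of the ring is then a representation that respects the pairing (is covariant) and satisfies an invariance condition. Our scheme for monoids has a similar shape. In Section~\ref{sec:graded} we give conditions under which a representation of the coefficients of a $\Z$-graded monoid extends to the whole monoid (Theorem~\ref{extension}). In Section~\ref{sec:rings} we show that $\V(S)$ is a $\Z$-graded monoid of this kind, with coefficients $\V(R)$ (Theorem~\ref{step}). The target monoid in Theorem~\ref{extension} has to satisfy an extra condition. In Section~\ref{sec:main} we show that the condition can always be arranged by adding units, and we deduce the main result.

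\section{Preliminaries: refinement monoids and exchange rings}
\label{sec:prelim}

Monoids are commutative and written additively, and $\N=\{0,1,2,\dots\}$. In a monoid $N$ we write $x\le y$ if $y=x+z$ for some $z$. An \emph{ideal} is a submonoid $I$ such that $x\le y\in I$ implies $x\in I$. We write $\id{x}$ for the ideal generated by $x$, and $G(I)$ for the Grothendieck group of $I$. The smallest ideal is the group of units, and $N$ is \emph{conical} if this group is zero. An \emph{order-unit} is an element $u$ with $\id u=N$.

We call $N$ a \emph{refinement monoid} if, whenever $x_1+x_2=y_1+y_2$, there are $z_{ij}$ with $x_i=z_{i1}+z_{i2}$ and $y_j=z_{1j}+z_{2j}$. In that case an element below $y_1+y_2$ is the sum of an element below $y_1$ and an element below $y_2$. It follows that sums of ideals are ideals, that the lattice of ideals is distributive, and that each element of $\id{c_1}\cap\dots\cap\id{c_n}$ is a sum of elements lying below all of the $c_i$. We use these facts without comment.

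By \cite[Lemma~2.1]{AGOP}, $N$ is separative if and only if
\begin{equation}\label{sep1}
x+z=y+z\ \text{ and }\ z\in\id x\cap\id y\quad\Longrightarrow\quad x=y.
\end{equation}
Applying this to $x+e$ and $y+e$ shows that in a separative monoid
\begin{equation}\label{sep2}
x+z=y+z\ \text{ and }\ z\in\id e\quad\Longrightarrow\quad x+e=y+e.
\end{equation}

\begin{deff}
A monoid satisfies \emph{condition} (CC) if, whenever $x+c_1=y+c_1$ and $x+c_2=y+c_2$, there is $c\in\id{c_1}\cap\id{c_2}$ with $x+c=y+c$.
\end{deff}

For an ideal $D$ of $N$, let $N[-D]$ be the monoid of formal differences $x-d$ with $x\in N$ and $d\in D$. Two elements of $N$ have the same image in $N[-D]$ exactly when they become equal after adding an element of $D$. Refinement, separativity and condition (CC) pass from $N$ to $N[-D]$. In each case one adds elements of $D$ until the given equations hold in $N$, and applies the property there.

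The decomposition arguments in the next two lemmas are of a standard kind; compare \cite{AGOP,Weh98}.

\begin{lemma}\label{common}
Let $N$ be a separative refinement monoid satisfying {\rm(CC)}, and let $c_1,\dots,c_n\in N$ with $n\ge1$. Suppose we are given finitely many pairs $(x,y)$, each satisfying $x+c_i=y+c_i$ for all $i$. Then there is an element $e$, below every $c_i$, such that $x+e=y+e$ for all of these pairs.
\end{lemma}

\begin{proof}
Repeated use of (CC) gives $c\in\bigcap_i\id{c_i}$ with $x+c=y+c$ for all the pairs. Write $c$ as a sum of elements $d$ lying below every $c_i$. By \eqref{sep2}, it is enough to find $e$ below every $c_i$ such that $\id e$ contains these summands.

Suppose that $c_i=e+c_i'$ for all $i$, and let $d$ be one of the summands. Decompose $d$ along $e+c_1'$, then decompose the part below $c_1'$ along $e+c_2'$, and so on. This gives $d=d'+d''$ with $d'\in\id e$ and $d''\le c_i'$ for all $i$. Then $e+d''$ lies below every $c_i$, and its ideal contains $e$ and $d$. Start with $e=0$ and treat the summands in turn.
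\end{proof}

We say that $g$ is \emph{spare in} $e$ if $e=e'+g$ for some $e'$ with $\id{e'}=\id e$. For example, $g$ is spare in $e$ if $2g\le e$.

\begin{lemma}\label{spare}
Let $N$ be a refinement monoid, let $e\in N$, and let $D$ be the ideal generated by the elements that are spare in $e$.
\begin{enumerate}[\upshape(i)]
\item If $a+e=b+e$, then $a=d+a'$ and $b=d+b'$, where $a'+e=b'+e$, $3a'\le e$ and $3b'\le e$.
\item If $e=e'+g_0$ with $\id{e'}=\id e$, and $z\in D$, then $e'=e''+g$ with $\id{e''}=\id e$ and $z\in\id{g_0+g}$.
\item In $N[-D]$, every element that is spare in $e$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $a_0=a$, $b_0=b$ and $e_0=e$. Refining $a_i+e_i=b_i+e_i$ gives
\[
a_i=d_i+a_{i+1},\quad b_i=d_i+b_{i+1},\quad e_i=a_{i+1}+e_{i+1}=b_{i+1}+e_{i+1}.
\]
Then $e=a_1+a_2+a_3+e_3=b_1+b_2+b_3+e_3$, and we can take $a'=a_3$ and $b'=b_3$.

(ii) By induction we may assume that $z$ is spare, say $e=e^*+z$ with $\id{e^*}=\id e$. Refine $e'+g_0=e^*+z$ as
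\[
e'=p+t,\quad g_0=q+r,\quad e^*=p+q,\quad z=t+r.
\]
Since $t\in\id{p+q}$, we have $t=g+t'$ with $g\in\id p$ and $t'\in\id q$. Put $e''=p+t'$. Then $e'=e''+g$ and $\id{e''}=\id{e'}$, and $z=g+t'+r\in\id{g_0+g}$.

(iii) Up to units, a spare element in $N[-D]$ is an element $g\in N$ for which $e+d=e'+g+d'$, with $d,d'\in D$ and $g\in\id{e'}+D$. Refinement gives $e=e_1+g_1+d_1$, $e'=e_1+d_2$ and $g=g_1+d_3$, with all $d_i\in D$. So $g_1=g_2+d_4$ with $g_2\in\id{e_1}$ and $d_4\in D$. Then $g_2$ is spare in $e$, and hence $g\in D$.
\end{proof}

Rings are unital and modules are right modules. We do not distinguish between a finitely generated projective $R$-module and its class in $\V(R)$. The functor $\V$ commutes with direct limits. For an ideal $F$ of $\V(R)$, let $I_F$ be its trace ideal, so that $YI_F$ is the sum of the images of all maps from members of $F$ to the module $Y$. Let $\cY_F$ be the class of modules $Y$ with $YI_F=0$. By considering $P/PI_F$, we see that for $P\in\V(R)$,
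\begin{equation}\label{trace}
P\in F\quad\Longleftrightarrow\quad \Hom_R(P,Y)=0\ \text{ for all }Y\in\cY_F.
\end{equation}

A ring $E$ is an \emph{exchange ring} if for each $a\in E$ there is an idempotent $\varepsilon\in Ea$ with $1-\varepsilon\in E(1-a)$. This condition is left--right symmetric \cite{Nich}, and it passes to quotients. If $E$ is an exchange ring and $F$ is an ideal of $\V(E)$, then
\begin{equation}\label{quot}
\V(E/I_F)\cong\V(E)/F,
\end{equation}
where $x$ and $y$ are identified in $\V(E)/F$ when $x+f=y+f'$ for some $f,f'\in F$ \cite[Proposition~1.4]{AGOP}.

We shall need two of Bergman's universal constructions.

\begin{thm}[{\cite[Theorems~5.1 and~5.2]{Berg}}]\label{bergman}
Let $R$ be a nonzero algebra over a field $k$.
\begin{enumerate}[\upshape(i)]
\item Let $R'$ be the $k$-algebra obtained from $R$ by adjoining the entries of a universal idempotent $r\times r$ matrix, where $r\ge1$. Then $\V(R')$ is obtained from $\V(R)$ by adjoining two generators, subject only to the relation that their sum is $r[R]$.
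\item Let $P,Q\in\V(R)$ be nonzero, and let $R'$ be the $k$-algebra obtained from $R$ by adjoining a universal isomorphism between $P\otimes_RR'$ and $Q\otimes_RR'$. Then $\V(R')$ is obtained from $\V(R)$ by imposing the relation $P=Q$.
\end{enumerate}
\end{thm}

\section{Representations of $\Z$-graded monoids}
\label{sec:graded}

A \emph{$\Z$-grading} of a monoid $H'$ is a homomorphism $\deg:H'\to\Z$. In the next theorem $H$ plays the part of the coefficient ring of a Cuntz--Pimsner ring. The $p_i$ and $q_j$ play the part of the two bimodules, and $(p_i,q_j)\mapsto p_i+q_j$ is the pairing.

\begin{thm}\label{extension}
Let $\iota:H\to H'$ be a homomorphism of finitely generated monoids. Suppose that $H'$ is $\Z$-graded, that $\iota(H)$ lies in degree $0$, and that the following hold.
\begin{enumerate}[\upshape(1)]
\item $H'$ is generated by $\iota(H)$, elements $p_1,\dots,p_m$ of degree $1$, and elements $q_1,\dots,q_n$ of degree $-1$, where $m,n\ge1$ and $p_i+q_j\in\iota(H)$ for all $i,j$.

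\medskip

\item If $\iota(h)\in\id{\iota(h')}$, then $h\in\id{h'}$.

\medskip

\item Let $F'$ be an ideal of $H'$, let $F=\iota^{-1}(F')$, and let $\rho:A\to B$ be a surjective homomorphism of abelian groups. If $\alpha:F\to A$ and $\beta:F'\to B$ are homomorphisms with $\beta\iota=\rho\alpha$, then there is a homomorphism $\alpha':F'\to A$ with $\alpha'\iota=\alpha$ and $\rho\alpha'=\beta$.
\end{enumerate}
Let $N$ be a separative refinement monoid satisfying {\rm(CC)}. Then for each homomorphism $\mu:H\to N$ there is a homomorphism $\mu':H'\to N$ with $\mu'\iota=\mu$.
\end{thm}

We fix the data of the theorem for the rest of this section. Call the elements of $H\oplus\N^{m+n}$ \emph{words}, and call the basis elements of $\N^{m+n}$ \emph{letters}. We denote the letters by $p_i$ and $q_j$, so that each word represents an element of $H'$. By R\'edei's theorem \cite{Redei}, the congruence of representing the same element is generated by finitely many pairs $(w_l,w_l')$, $1\le l\le s$.

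An \emph{assignment} is a homomorphism $x$ from the words to $N$ that agrees with $\mu$ on $H$. It is determined by its values on the letters. We call $x$ \emph{covariant} if $x(p_i)+x(q_j)=\mu(h)$ whenever $p_i+q_j=\iota(h)$. We call $x$ \emph{invariant} if $x(w_l)=x(w_l')$ for all $l$. Our task is to find an invariant assignment.

The proof needs two lemmas. The first will produce a covariant assignment.

\begin{lemma}\label{segre}
Let $(K_{ij})$ be an $m\times n$ matrix over $N$ with $K_{ij}+K_{i'j'}=K_{ij'}+K_{i'j}$ for all $i,i',j,j'$. Then there are $x_i,y_j\in N$ with $K_{ij}=x_i+y_j$.
\end{lemma}

\begin{proof}
The statement is trivial for one row or one column, and for size $2\times2$ it is the refinement property. We show that sizes $m\times2$ and $m\times n$ together imply size $m\times(n+1)$. This gives size $2\times n$ for all $n$, then size $m\times 2$ by transposition, and then all sizes.

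Write $K_{ij}=x_i+y_j$ for $j\le n$, and put $z_i=K_{i,n+1}$. Then $x_i+z_{i'}+y_j=x_{i'}+z_i+y_j$ for all $i,i'$ and all $j\le n$. By Lemma~\ref{common}, we can write $y_j=e+y_j'$ with $x_i+e+z_{i'}=x_{i'}+e+z_i$ for all $i,i'$. So the $m\times2$ matrix with rows $(x_i+e,z_i)$ satisfies the hypothesis, and we have $x_i+e=x_i'+t$ and $z_i=x_i'+t'$ for some $x_i',t,t'$. Then $K_{ij}=x_i'+(t+y_j')$ for $j\le n$, and $K_{i,n+1}=x_i'+t'$.
\end{proof}

The second lemma corrects an assignment by units. For $c\in N$, let $\Gamma(c)$ be the group of units $u$ with $c+u=c$. By \eqref{sep2}, $\Gamma(d)\subseteq\Gamma(c)$ whenever $d\in\id c$. For an ideal $\fp$, put $\Gamma(\fp)=\bigcup_{c\in\fp}\Gamma(c)$. Condition (CC) gives
\begin{equation}\label{gammacap}
\Gamma(c)\cap\Gamma(c')=\Gamma(\id c\cap\id{c'}).
\end{equation}

\begin{lemma}\label{correct}
Suppose that every element that is spare in $e\in N$ is a unit. Let $x$ be an assignment with $x(w_l)+e=x(w_l')+e$ for all $l$. Then $x$ can be made invariant by adding elements of $\Gamma(e)$ to its values on the letters.
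\end{lemma}

\begin{proof}
Put $\Gamma=\Gamma(e)$. By Lemma~\ref{spare}(i), $x(w_l')=x(w_l)+v_l$ for some $v_l\in\Gamma$. So the values of $x$ on two words representing the same element of $H'$ differ by an element of $\Gamma$.

For a letter $t$, let $n_{lt}$ be its multiplicity in $w_l'$ minus its multiplicity in $w_l$. Adding $u_t\in\Gamma$ to each $x(t)$ gives an invariant assignment exactly when
\[
r_l:=v_l+\sum_tn_{lt}u_t\quad\text{lies in}\quad\Delta_l:=\Gamma\cap\Gamma(x(w_l))\qquad\text{for all }l.
\]
Let $\Sigma\subseteq\Gamma^s$ be the subgroup of all $(\delta_l-\sum_tn_{lt}u_t)_l$ with $\delta_l\in\Delta_l$ and $u_t\in\Gamma$. We must show that $v=(v_l)_l$ lies in $\Sigma$.

We first describe how $\Gamma$ decomposes. Suppose that $\id{d_1}\cap\id{d_2}$ consists of units. We claim that
\begin{equation}\label{gammasum}
\Gamma(d_1+d_2)=\Gamma(d_1)\oplus\Gamma(d_2).
\end{equation}
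The sum is direct by \eqref{gammacap}. Given $u\in\Gamma(d_1+d_2)$, refine $d_1+d_2=(d_1+u)+d_2$ as
\[
d_1=z_{11}+z_{12},\quad d_2=z_{21}+z_{22},\quad d_1+u=z_{11}+z_{21},\quad d_2=z_{12}+z_{22}.
\]
Then $z_{12}$ and $z_{21}$ are units. The unit $u'=z_{21}-z_{12}$ lies in $\Gamma(d_2)$, and $u-u'\in\Gamma(d_1)$. This proves \eqref{gammasum}.

Now let $e=c+c'$. An element below both $c$ and $c'$ is spare in $e$, so $\id c\cap\id{c'}$ consists of units and $\Gamma=\Gamma(c)\oplus\Gamma(c')$. Each $d\in\id e$ is a sum $d_1+d_2$ with $d_1\in\id c$ and $d_2\in\id{c'}$. By \eqref{gammasum}, the two projections of $\Gamma$ map $\Gamma(d)$ into $\Gamma(d_1)$ and $\Gamma(d_2)$ respectively. In view of \eqref{gammacap}, they preserve each $\Delta_l$, and hence they preserve $\Sigma$.

Suppose that $v\notin\Sigma$. By Zorn's lemma, there is an ideal $\fp\subseteq\id e$ that is maximal subject to $v\notin\Sigma+\Gamma(\fp)^s$. We claim that if $e=c+c'$, then $c$ or $c'$ lies in $\fp$. Suppose that neither does. Then $v\in\Sigma+\Gamma(\fp+\id c)^s$ by maximality. Since $\id{c'}\cap(\fp+\id c)\subseteq\fp$, the component of $v$ in $\Gamma(c')^s$ lies in $\Sigma+\Gamma(\fp)^s$. By symmetry so does the other component, which is a contradiction.

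Consider the ideal $\fP=\{y\in N:\id y\cap\id e\subseteq\fp\}$. If $y\notin\fP$, then some $c\notin\fp$ lies below both $y$ and $e$. By the claim, $e=c+c'$ with $c'\in\fp$. Therefore
\begin{equation}\label{outside}
\Gamma=(\Gamma\cap\Gamma(y))+\Gamma(\fp)\qquad\text{for }y\notin\fP.
\end{equation}

Let $F'$ be the ideal of $H'$ consisting of the elements represented by words $w$ with $x(w)\in\fP$. Put $A=G(\fP)$, and let $B$ be the quotient of $A$ by the image of $\Gamma$. Then $\mu$ induces $\alpha:\iota^{-1}(F')\to A$, and $x$ induces $\beta:F'\to B$. Let $\alpha'$ be given by Condition~(3). For each letter $t$ representing an element of $F'$, choose $u_t\in\Gamma$ with $\alpha'(t)=x(t)+u_t$ in $A$. For the other letters put $u_t=0$.

If $x(w_l)\in\fP$, then $r_l$ is zero in $A$, because $\alpha'$ is a homomorphism on $F'$. So $r_l\in\Gamma(\fP)$, and $r_l\in\Gamma(\fp)$ by \eqref{gammacap}. If $x(w_l)\notin\fP$, then $r_l\in\Delta_l+\Gamma(\fp)$ by \eqref{outside}. Hence $v\in\Sigma+\Gamma(\fp)^s$, contrary to the choice of $\fp$.
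\end{proof}

\begin{proof}[Proof of Theorem~\ref{extension}]
We begin by showing that $\iota(h)=\iota(h')$ implies $\mu(h)=\mu(h')$. Put $F'=\id{\iota(h)}$. By Condition~(2), $F=\iota^{-1}(F')$ equals both $\id h$ and $\id{h'}$. Condition~(3), with $A=G(F)$ and $B=0$, shows that $h=h'$ in $G(F)$. So $h+z=h'+z$ for some $z\in F$, and $\mu(h)=\mu(h')$ by \eqref{sep1}.

We may therefore define $K_{ij}=\mu(h)$, where $\iota(h)=p_i+q_j$. This matrix satisfies the hypothesis of Lemma~\ref{segre}. So $K_{ij}=x_i+y_j$ for some $x_i,y_j$, and $p_i\mapsto x_i$, $q_j\mapsto y_j$ is a covariant assignment $x$. By pairing off letters, we see that any covariant assignment takes equal values on two words of degree $0$ that represent the same element.

If $w_l$ has degree $d\ge0$, apply this to $w_l+dq_j$ and $w_l'+dq_j$. Using \eqref{sep2}, we get $x(w_l)+y_j=x(w_l')+y_j$ for every $j$. Likewise, if $d<0$, then $x(w_l)+x_i=x(w_l')+x_i$ for every $i$. By Lemma~\ref{common}, we can write $x_i=x_i'+e^+$ and $y_j=y_j'+e^-$ in such a way that $e=e^++e^-$ satisfies $x(w_l)+e=x(w_l')+e$ for all $l$. Note that
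\begin{equation}\label{slack}
K_{ij}=x_i'+e+y_j'.
\end{equation}

We shall repeatedly use the following observation. If $g$ is a unit, then adding $g$ to the values of the $p_i$ and subtracting it from the values of the $q_j$ changes the value of a word $w$ by $\deg(w)g$. It therefore preserves invariance. In particular, the assignment $p_i\mapsto x_i'+e$, $q_j\mapsto y_j'$ is invariant in $N[-\id e]$. By \eqref{sep2}, its values on $w_l$ and $w_l'$ agree after adding $e$.

Let $D\subseteq\id e$ be the ideal generated by the elements that are spare in $e$. By Lemma~\ref{spare}(iii), we can apply Lemma~\ref{correct} in $N[-D]$. We obtain $a_j,b_j\in D$ with $a_j+e=b_j+e$ in $N[-D]$, such that
\[
p_i\mapsto x_i'+e,\qquad q_j\mapsto y_j'+a_j-b_j
\]
is invariant in $N[-D]$. By \eqref{sep2}, $a_j+e=b_j+e$ holds in $N$ as well. It remains to remove the negative terms and return to $N$.

Put $e_0=e$, and suppose that $e_{j-1}$ has been chosen with $\id{e_{j-1}}=\id e$. Then $a_j+e_{j-1}=b_j+e_{j-1}$. By Lemma~\ref{spare}(i), we may assume that $3b_j\le e_{j-1}$, without changing $a_j-b_j$. So $e_{j-1}=e_j+2b_j$ with $\id{e_j}=\id e$. After $n$ steps we have $e=e_n+2b$, where $b=\sum_jb_j$. The assignment
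\[
x^1:\quad p_i\mapsto x_i'+e_n,\qquad q_j\mapsto y_j'+a_j+b+\sum_{j'\ne j}b_{j'}
\]
takes values in $N$. It is invariant in $N[-D]$, by the observation above applied to $-2b$. It is covariant by \eqref{slack}, since $a_j+e_n=b_j+e_n$.

Choose $z\in D$ with $x^1(w_l)+z=x^1(w_l')+z$ for all $l$. By Lemma~\ref{spare}(ii), $e_n=e''+g$ with $\id{e''}=\id e$ and $z\in\id{b+g}$. Define
\[
x^2:\quad p_i\mapsto x_i'+e'',\qquad q_j\mapsto x^1(q_j)+g.
\]
This assignment is covariant, so $x^2(w_l)=x^2(w_l')$ when $w_l$ has degree $0$. It is also invariant in $N[-\id{b+g}]$, and $b+g\in\id{x^2(t)}$ for every letter $t$. If $w_l$ has nonzero degree, then both $w_l$ and $w_l'$ contain a letter, and so $x^2(w_l)=x^2(w_l')$ by \eqref{sep1}. Thus $x^2$ is invariant.
\end{proof}

\begin{example}
Condition (3) cannot be omitted. Let $H=N=\langle s,h\mid s+h=s\rangle$. This is a graph monoid, and so a separative refinement monoid \cite{AMP}. It satisfies (CC) because its ideals form a chain. Let $H'=\langle p,q,h\mid p+h=p,\ q+h=q\rangle$, with $\iota(s)=p+q$ and $\iota(h)=h$. Conditions (1) and (2) hold. However, in any decomposition $s=x+y$ one summand is a multiple of $h$, and so does not absorb $h$. Hence the identity map of $H$ does not extend to $H'$.
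\end{example}

\section{Exchange idempotents and $\Z$-graded monoids}
\label{sec:rings}

From now on $k$ is a finite field. In this section we describe a class of $k$-algebras for which adjoining an exchange idempotent leads to the situation of Theorem~\ref{extension}.

Let $\Lambda$ be a finite-dimensional hereditary $k$-algebra. Write $D\perp Y$ if $\Hom_\Lambda(D,Y)=0=\Ext^1_\Lambda(D,Y)$. A class of finite $\Lambda$-modules is \emph{wide} if it is closed under kernels, cokernels and extensions. It is then an abelian category whose objects have finite length. For any class $\cY$ of modules, the finite modules $D$ with $D\perp Y$ for all $Y\in\cY$ form a wide class (compare \cite[Proposition~1.1]{GL}).

A \emph{semibrick} is a finite set $\cS$ of finite modules whose endomorphism rings are division rings, with no nonzero maps between distinct members. The class $\Filt\cS$ of modules having a finite filtration with factors in $\cS$ is wide \cite[Section~1.2]{Ringel}. Given $\cS$, we call a module $Y$ \emph{local} if $T\perp Y$ for all $T\in\cS$. Local modules are closed under kernels, cokernels and direct sums.

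\begin{deff}
A $k$-algebra $R$ is \emph{finitary} if there are $\Lambda$ and $\cS$ as above, a finite projective $\Lambda$-module $X$, and a $k$-linear equivalence from $R$-modules to local $\Lambda$-modules under which the underlying vector space functor corresponds to $\Hom_\Lambda(X,-)$. We call $(\Lambda,\cS,X)$ a \emph{model} of $R$, and we identify $R$-modules with local modules.
\end{deff}

Let $R$ be finitary and $a\in R$. Put $a_0=1-a$ and $a_1=a$. Let $S$ be the $k$-algebra obtained from $R$ by adjoining $s_0$ and $s_1$, subject to the relations
\begin{equation}\label{CK}
s_ia_is_j=\delta_{ij}s_i\quad(i,j\in\{0,1\}),\qquad s_0a_0+s_1a_1=1.
\end{equation}
Then $\varepsilon=s_1a$ is an idempotent with $\varepsilon\in Sa$ and $1-\varepsilon\in S(1-a)$.

\begin{thm}\label{step}
Let $R$ be a finitary $k$-algebra, and let $a\in R$ with $a^2\ne a$. Then the algebra $S$ defined by \eqref{CK} is finitary. Moreover, $\V(S)$ has a $\Z$-grading for which $\iota:\V(R)\to\V(S)$, $P\mapsto P\otimes_RS$, satisfies the hypotheses of Theorem~\ref{extension}.
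\end{thm}

We prepare for the proof with three lemmas. The first is a version of Schofield's description of the projective modules over a universal localisation of a hereditary ring \cite{Scho}. We include a proof in the form that we need.

Fix a model $(\Lambda,\cS,X)$ of $R$. Call a module $D$ \emph{torsion-free} if $\Hom_\Lambda(T,D)=0$ for all $T\in\cS$. Submodules of local modules are torsion-free, and so are proper submodules of members of $\cS$.

Given a finite torsion-free module $D$, form a chain $D=D^0\subseteq D^1\subseteq\cdots$ of universal extensions. That is, $D^{r+1}/D^r$ is a finite direct sum of members of $\cS$, and the connecting map
\[
\Hom_\Lambda(T,D^{r+1}/D^r)\to\Ext^1_\Lambda(T,D^r)
\]
is bijective for each $T\in\cS$. Each $D^r$ is then torsion-free, and the maps $\Ext^1_\Lambda(T,D^r)\to\Ext^1_\Lambda(T,D^{r+1})$ are zero. Hence $L(D):=\bigcup_rD^r$ is local, and restriction gives
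\[
\Hom_R(L(D),Y)\cong\Hom_\Lambda(D,Y)\qquad\text{for all local }Y.
\]
For an arbitrary finite $D$, we repeatedly factor out images of members of $\cS$ until we reach a torsion-free quotient $\bar D$, and we put $L(D)=L(\bar D)$. The displayed isomorphism still holds. In particular, $L(X)=R$.

Let $\cE$ be the class of finite modules $D$ with $\Ext^1_\Lambda(D,Y)=0$ for all local $Y$. It contains $\cS$ and the finite projective modules. It is closed under submodules, extensions and $D\mapsto\bar D$. For $D\in\cE$, the functor $\Hom_\Lambda(D,-)$ on local modules is exact and preserves direct sums, so $L(D)\in\V(R)$. A short exact sequence in $\cE$ gives a short exact sequence of these functors, so $L:\cE\to\V(R)$ is additive on short exact sequences.

A \emph{core} of $P\in\V(R)$ is a $\Lambda$-submodule $D\subseteq P$ such that $D\in\cE$ and the induced map $L(D)\to P$ is an isomorphism. Every torsion-free $D\in\cE$ is a core of $L(D)$.

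\begin{lemma}\label{cores}
Let $P\in\V(R)$.
\begin{enumerate}[\upshape(i)]
\item Every finite $\Lambda$-submodule of $P$ lies in a core.
\item Any two cores $D,D'$ of $P$ lie in a submodule $E$ such that $E/D$ and $E/D'$ belong to $\Filt\cS$.
\item $\V(R)$ is generated by the modules $L(A)$, where $A$ is a submodule of $X$ or of a member of $\cS$. In particular, $\V(R)$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $P\oplus P'=R^n=\bigcup_rE^r$, where $(E^r)$ is the chain of universal extensions starting at $\bar X^n$. Each $E^r$ lies in $\cE$, so all finite submodules of $R^n$ lie in $\cE$. Put $D=P\cap E^r$. Then $E^r/D$ embeds in $P'$, so it lies in $\cE$. For local $Y$, each map $D\to Y$ therefore extends to $E^r$, and hence to $R^n$. Thus $\Hom_R(P,Y)\to\Hom_\Lambda(D,Y)$ is surjective. It is also injective once $r$ is so large that $D$ contains the images of finitely many maps $X\to P$ that generate $P$ over $R$. This proves (i).

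The core $D$ just constructed has a filtration whose factors are submodules of $\bar X$ or of members of $\cS$. A submodule of $\bar X$ and its preimage in $X$ have the same image under $L$. Since $k$ is finite, a finite module has only finitely many submodules, and (iii) follows.

For (ii), use the chains starting at $D$ and $D'$ to choose $D+D'\subseteq E\subseteq E'\subseteq E''$ with $E/D$, $E'/D'$ and $E''/D$ in $\Filt\cS$. Then $E''/E$ is the cokernel of $E/D\to E''/D$, and $E/D'$ is the kernel of $E'/D'\to E''/E$. So both belong to $\Filt\cS$.
\end{proof}

We shall enlarge models as follows. Given finitely many finite projective $\Lambda$-modules $X_i$, there is a triangular matrix algebra $\Lambda'$ whose modules are the tuples $(Y;(Y_i)_i)$. Here $Y$ is a $\Lambda$-module and each $Y_i$ is a vector space with a linear map $Y_i\to\Hom_\Lambda(X_i,Y)$. The new indecomposable projective $\Lambda'$-modules $P_i$ represent the functors $Y_i$. The radical of $P_i$ is $X_i$, so $\Lambda'$ is hereditary. We regard $\Lambda$-modules as tuples with all $Y_i=0$. The groups $\Hom$ and $\Ext^1$ from a $\Lambda$-module into a tuple depend only on the entry $Y$ of the tuple.

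\begin{lemma}\label{closure}
The class of finitary algebras contains $k$. It is closed under adjoining the entries of a universal idempotent matrix, adjoining a free variable, and universally inverting a map between finitely generated projective modules.
\end{lemma}

\begin{proof}
The triple $(k,\emptyset,k)$ is a model of $k$.

Let $f:D\to D'$ be a map in $\cE$, and let $\cY$ be the class of local modules $Y$ for which $\Hom_\Lambda(f,Y)$ is bijective. We claim that $\cY$ is the class of local modules for another semibrick. Since $\Lambda$ is hereditary, the cone of $f$ in the derived category is $(\ker f)[1]\oplus\coker f$. So $Y\in\cY$ if and only if $W\perp Y$, where $W$ is the direct sum of $\ker f$, $\coker f$ and the members of $\cS$. The composition factors of $W$, in the wide class of finite modules perpendicular to $\cY$, form the required semibrick.

A map $\sigma$ between finitely generated projective $R$-modules restricts to a map between cores, by Lemma~\ref{cores}(i). The modules over the universal localisation at $\sigma$ are the $R$-modules $Y$ for which $\Hom_R(\sigma,Y)$ is bijective. So the claim settles the last construction.

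A universal idempotent $r\times r$ matrix acts on an $R$-module $Y$ through a decomposition of the vector space $\Hom_\Lambda(X^r,Y)$. This amounts to two spaces $Y_1,Y_2$ with maps to $\Hom_\Lambda(X^r,Y)$ whose sum is bijective. Similarly, the action of a free variable amounts to a space $Y_1$ with two maps to $\Hom_\Lambda(X,Y)$, the first of which is bijective. In both cases we pass to the corresponding algebra $\Lambda'$ and apply the claim to a map between projective $\Lambda'$-modules.
\end{proof}

For an ideal $F$ of $\V(R)$, let $\cW_F$ be the wide class of finite $\Lambda$-modules $D$ with $D\perp Y$ for all $Y\in\cY_F$. It contains $\cS$ and all cores of members of $F$.

\begin{lemma}\label{euler}
Let $D$ be a finite module with $\Ext^1_\Lambda(D,Y)=0$ for all $Y\in\cY_F$. Choose a resolution $0\to C_1\to C_0\to D\to0$ by finite projective modules, and let $d:L(C_1)\to L(C_0)$ be the induced map.
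\begin{enumerate}[\upshape(i)]
\item There are $Q\in F$ and $q:L(C_1)\to Q$ such that $(d,q):L(C_1)\to L(C_0)\oplus Q$ is split injective. Its cokernel $K$ satisfies $\Hom_R(K,Y)\cong\Hom_\Lambda(D,Y)$ for $Y\in\cY_F$. In particular, $K\in F$ if and only if $D\in\cW_F$.
\item Let $\alpha$ be a homomorphism from $F$ to an abelian group. Then $\chi_\alpha(D)=\alpha(K)-\alpha(Q)$ is a well-defined function on $\cW_F$ that is additive on short exact sequences. If $D\in\cW_F\cap\cE$, then $\chi_\alpha(D)=\alpha(L(D))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $P=L(C_1)$. By hypothesis, the quotient map $P\to P/PI_F$ factors through $d$. So there is $\sigma:L(C_0)\to P$ such that $1-\sigma d$ has image in $PI_F$. Since $P$ is finitely generated and projective, $1-\sigma d$ factors through a map $q:P\to Q$ with $Q\in F$. Then $(d,q)$ is split injective. The formula for $\Hom_R(K,Y)$ holds because $\Hom_R(Q,Y)=0$. The last assertion follows from \eqref{trace}.

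(ii) If $(Q',q',K')$ is another choice, then the cokernel of $(d,q,q')$ is isomorphic to both $K\oplus Q'$ and $K'\oplus Q$. Any resolution is the direct sum of the minimal one and an identity map. So $\chi_\alpha$ is well defined.

For a short exact sequence, the horseshoe lemma gives a block triangular $d$. A block triangular map with split injective diagonal blocks is split injective, and its cokernel is the direct sum of their cokernels. This proves additivity. Finally, if $D\in\cE$, then $d$ is split injective with cokernel $L(D)$, and we can take $Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{step}]
We first construct a model of $S$. An $S$-module is the same as an $R$-module $Y$ with two subspaces $Y_0,Y_1$ for which
\[
\theta_Y:Y_0\oplus Y_1\to Y,\qquad(y_0,y_1)\mapsto y_0(1-a)+y_1a,
\]
is bijective. Indeed, the relations \eqref{CK} say exactly that $y\mapsto(ys_0,ys_1)$ is inverse to $\theta_Y$, where $Y_i=Ys_i$.

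Let $(\Lambda,\cS,X)$ be a model of $R$, and form $\Lambda'$ using $X_0=X_1=X$. Regard $a$ and $a-1$ as maps $X\to R$. Let $C$ be a core of $R$ of least dimension that contains the images of both maps. Let $T$ be the tuple $(C;k,k)$ whose structure maps send $1$ to $a$ and to $a-1$ respectively.

There is an exact sequence $0\to X^2\to C\oplus P_0\oplus P_1\to T\to0$. Let $(Y;Y_0,Y_1)$ be a tuple in which $Y$ is an $R$-module. Applying $\Hom_{\Lambda'}$ into this tuple identifies $\Hom$ and $\Ext^1$ from $T$ with the kernel and cokernel of
\[
Y\oplus Y_0\oplus Y_1\to Y^2,\qquad(y,y_0,y_1)\mapsto(ya-y_0,\ y(a-1)-y_1).
\]
The sequence $0\to Y\to Y^2\to Y\to0$, with maps $y\mapsto(ya,y(a-1))$ and $(y_0,y_1)\mapsto y_0(1-a)+y_1a$, is exact. So these groups are the kernel and cokernel of $\theta_Y$. Thus $S$-modules are exactly the tuples that are local for $\cS'=\cS\cup\{T\}$.

We check that $\cS'$ is a semibrick. An endomorphism of $T$ extends to left multiplication by some $w\in R$, with $wa=\lambda a$ and $w(a-1)=\lambda'(a-1)$ for scalars $\lambda,\lambda'$. Since $a(a-1)\ne0$, we get $\lambda=\lambda'$ and $w=\lambda$. There are no nonzero maps from members of $\cS$ to $T$, because $C$ is torsion-free.

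A map from $T$ to a $\Lambda$-module $U$ is a map $h:C\to U$ that kills $a$ and $a-1$. If $U$ is finite and torsion-free, then $h$ extends to an $R$-linear map $R\to L(U)$ killing $a$ and $a-1$, and so $h=0$. Consequently a nonzero map from $T$ to a member of $\cS$ would be surjective on $C$. Its kernel in $C$ would be a smaller core containing the images of $a$ and $a-1$, which is impossible. Hence $(\Lambda',\cS',X)$ is a model of $S$.

We use primes for the objects attached to this model. For $D\in\cE$ we have $D\in\cE'$ and $L'(D)=L(D)\otimes_RS$. We have just seen that there are no nonzero maps from $T$ to a finite torsion-free $\Lambda$-module. So a core of $P\in\V(R)$ is also a core of $\iota(P)$. Both $\V(R)$ and $\V(S)$ are finitely generated, by Lemma~\ref{cores}(iii).

\medskip
\noindent\emph{The grading and Condition} (1).
The function $\dim D_0-\dim D_1$ on finite tuples is additive and vanishes on $\cS'$. By Lemma~\ref{cores}(ii), evaluating it on cores defines a homomorphism $\deg:\V(S)\to\Z$, and this vanishes on $\iota(\V(R))$.

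By Lemma~\ref{cores}(iii), $\V(S)$ is generated by $\iota(\V(R))$ and the modules $L'(A)$, where $A$ is a proper subtuple of $T$ with $A_0\neq 0$ or $A_1\ne0$. Those with $A_1=0$ have degree $1$; call them the $p_i$. Those with $A_0=0$ have degree $-1$; call them the $q_j$. Both kinds occur.

Let $B$ be either a subtuple of $T$ with $B_0=B_1=k$, or the direct sum of two subtuples of opposite kinds. To establish Condition (1), it suffices to show that $L'(B)\in\iota(\V(R))$.

There is a map $B\to T$ that is bijective on $B_0$ and $B_1$, and the underlying $\Lambda$-module of $B$ lies in $\cE$. Applying $L$ to this module, we obtain $I\in\V(R)$, elements $x,y\in I$, and a map $\varphi:I\to R$ with $\varphi(x)=a$ and $\varphi(y)=a-1$. For an $S$-module $Y$,
\[
\Hom_{\Lambda'}(B,Y)=\{f\in\Hom_R(I,Y):f(x)\in Y_0,\ f(y)\in Y_1\}.
\]
We have $I=\ker\varphi\oplus(x-y)R$. Moreover $x=(x-y)a+\kappa$, where $\kappa=x(1-a)+ya\in\ker\varphi$.

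Let $f:\ker\varphi\to Y$ be $R$-linear, and put $(y_0,y_1)=\theta_Y^{-1}(f(\kappa))$. An extension of $f$ belonging to the displayed set must send $x$ to $y_0$ and $y$ to $y_1$. The extension with $f(x-y)=y_0-y_1$ does so. Hence restriction to $\ker\varphi$ is a natural bijection, and $L'(B)\cong\iota(\ker\varphi)$.

\medskip
\noindent\emph{Condition} (2).
Let $Q\in\V(R)$, put $F=\id Q$, and let $\bar R=R/I_F$. We show that every $\bar R$-module $Y$ embeds in an $S$-module annihilated by $I_F$. If $a-a^2\in I_F$, take $Y$ itself, with $Y_0=Y(1-a)$ and $Y_1=Ya$.

Otherwise, suppose that we have an $\bar R$-module $Y$ and subspaces $Y_0,Y_1$ with $\theta_Y$ injective. For each $c$ in a basis of a complement to the image of $\theta_Y$, adjoin a free summand $z_c\bar R$ to $Y$. Adjoin $c+z_ca$ to $Y_0$ and $c+z_c(a-1)$ to $Y_1$. The new map $\theta$ sends this pair to $c$, so its image contains $Y$.

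The new $\theta$ is injective. Indeed, if an element of its kernel involves these two vectors with coefficients $\lambda_c$ and $\lambda_c'$, then the $z_c$-component gives $(\lambda_c-\lambda_c')(a-a^2)=0$ in $\bar R$. So $\lambda_c=\lambda_c'$, and the component in $Y$ then shows that the element is zero. Starting from $Y_0=Y_1=0$ and repeating this step countably many times, we obtain the required $S$-module $\hat Y$.

Now suppose that $\iota(P)\in\id{\iota(Q)}$. Since $\Hom_S(\iota(Q),\hat Y)=0$, we have $\Hom_R(P,\hat Y)=0$, and so $\Hom_R(P,Y)=0$. Thus $P\in\id Q$ by \eqref{trace}.

\medskip
\noindent\emph{Condition} (3).
Let $F'$, $F$, $\rho$, $\alpha$ and $\beta$ be as in Theorem~\ref{extension}. Each $Y\in\cY'_{F'}$ restricts to a member of $\cY_F$, so $\cW_F\subseteq\cW'_{F'}$. Applying $-\otimes_RS$ to the data of Lemma~\ref{euler} shows that $\chi_\beta=\rho\chi_\alpha$ on $\cW_F$.

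We claim that the simple objects of $\cW_F$ remain simple in $\cW'_{F'}$. Let $U\in\cW'_{F'}$ be a submodule of some $D\in\cW_F$. Since $\Lambda$ is hereditary, $\Ext^1_\Lambda(U,Y)=0$ for all $Y\in\cY_F$. Let $K$ be the module associated with $U$ in Lemma~\ref{euler}(i). For $Y\in\cY'_{F'}$,
\[
\Hom_S(\iota(K),Y)=\Hom_R(K,Y)\cong\Hom_\Lambda(U,Y)=0.
\]
So $\iota(K)\in F'$ by \eqref{trace}. Hence $K\in F$, and therefore $U\in\cW_F$. This proves the claim.

An additive function on $\cW'_{F'}$ can be prescribed freely on the simple objects. By the claim and the surjectivity of $\rho$, there is an additive function $\chi$ on $\cW'_{F'}$, with values in the domain of $\rho$, that extends $\chi_\alpha$ and satisfies $\rho\chi=\chi_\beta$. We have $\rho\chi(T)=\beta(L'(T))=0$. So the function
\[
\chi'(D)=\chi(D)-(\dim D_0)\chi(T)
\]
has the same two properties. It vanishes on $T$, and it vanishes on $\cS$ because $\chi_\alpha$ does.

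By Lemma~\ref{cores}(ii), evaluating $\chi'$ on cores defines a homomorphism $\alpha'$ on $F'$. By Lemma~\ref{euler}(ii), we have $\rho\alpha'=\beta$ and $\alpha'\iota=\alpha$.
\end{proof}

\section{Application to the Realisation Problem}
\label{sec:main}

We can now state the main result.

\begin{thm}\label{main}
Let $M$ be a countable separative conical refinement monoid with an order-unit $u$, and let $k$ be a finite field. Then there are a countable exchange $k$-algebra $E$ and an isomorphism $\V(E)\cong M$ that sends $[E]$ to $u$.
\end{thm}

Theorem~\ref{extension} cannot be applied directly to $M$, because (CC) fails even for graph monoids. In $\langle c_1,c_2,h\mid c_1+h=c_1,\ c_2+h=c_2\rangle$, for instance, we have $\id{c_1}\cap\id{c_2}=\N h$, and no element of this ideal absorbs $h$. The next lemma removes the obstruction by adding units that record how an equality comes about. The map $\partial$ in its proof is modelled on the first boundary map in the homology of an ample groupoid \cite{Matui}. The argument for separativity is a special case of the one behind the extension theorem of \cite[Section~4]{AGOP}.

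\begin{lemma}\label{cover}
Let $M$ be a countable separative conical refinement monoid with an order-unit $u$. Then there are a countable separative refinement monoid $N$ satisfying {\rm(CC)} and a surjective homomorphism $\pi:N\to M$ such that $\pi(x)=\pi(y)$ if and only if $x$ and $y$ differ by a unit.
\end{lemma}

\begin{proof}
We use Dobbertin's theorem \cite{Dob} (see also \cite[Section~4.6]{WehBook}). It provides a second countable Stone space $\Omega$ and a finitely additive $M$-valued measure $\nu$ on its clopen sets, with the following properties:
\begin{itemize}
\item $\nu(\Omega)=u$, and $\nu(U)=0$ only if $U=\emptyset$;
\item if $\nu(U)=x+y$, then $U$ is a disjoint union of clopen sets of measures $x$ and $y$.
\end{itemize}
By a back-and-forth argument, there is a $\nu$-preserving homeomorphism between any two clopen sets of equal measure. Choose one for each ordered pair of such sets. Let $\Phi$ be the resulting countable family of maps $\phi:U_\phi\to V_\phi$.

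The measure extends to a surjective homomorphism $\nu:C(\Omega,\N)\to M$. By refinement, if $\nu(f)=\nu(g)$, then $f=\sum_l1_{U_l}$ and $g=\sum_l1_{V_l}$ for clopen sets with $\nu(U_l)=\nu(V_l)$.

Put $Z=\bigoplus_{\phi\in\Phi}C(U_\phi,\Z)$. For $\zeta\in Z$, define
\[
\partial\zeta=\sum_\phi(\phi_*\zeta_\phi-\zeta_\phi)\in C(\Omega,\Z),\qquad\|\zeta\|=\sum_\phi\nu(|\zeta_\phi|)\in M.
\]
For $f\in C(U_\phi,\N)$, let $[f]_\phi\in Z$ have $\phi$-component $f$ and all other components zero. Let $N$ be the quotient of $C(\Omega,\N)\times Z$ by the equivalence relation generated by the moves
\[
(h+f,\ \xi+[f]_\phi)\ \longleftrightarrow\ (h+\phi_*f,\ \xi).
\]
This relation is a congruence. The moves preserve $\nu(f)$ and $f+\partial\xi$ for a pair $(f,\xi)$. If $(f,\xi)$ and $(g,\eta)$ are equivalent, then $\|\xi-\eta\|\in\id{\nu(f)}$.

Put $\pi(f,\xi)=\nu(f)$. The units of $N$ are the classes of the pairs $(0,\xi)$. By the description of pairs of functions with equal measure, $\pi(x)=\pi(y)$ exactly when $x$ and $y$ differ by a unit. In particular, $x\le y$ if and only if $\pi(x)\le\pi(y)$.

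Next we check refinement. Suppose that one side of a move is written as a sum of two pairs. We can split $f$ into two parts accordingly and perform the move on each summand. So any equation $x_1+x_2=y_1+y_2$ in $N$ lifts to an equation in $C(\Omega,\N)\times Z$, which is a refinement monoid.

For separativity, suppose that $2x=x+y=2y$. Then $\pi(x)=\pi(y)$, so $x$ and $y$ differ by a unit. Refine $x+x=x+y$ as
\[
x=p+q=r+t,\qquad x=p+r,\qquad y=q+t.
\]
Since $p\le r+t$, we can write $p=p'+p''$ with $p'\le r$ and $t=p''+t'$. Replacing $(p,q,r,t)$ by $(p',q+p'',r+p'',t')$, we may assume that $p\le r$. Since $p\le y=q+t$, a second replacement of this kind also gives $p\le q$. Now $\pi(p)+\pi(q)=\pi(p)+\pi(r)$, and \eqref{sep1} in $M$ gives $r=q+v$ for some unit $v$. Then $x=p+r=x+v$ and $x=r+t=y+v$, so $x=y$.

Finally we prove (CC). Let $x=(f,\xi)$ and $y=(g,\eta)$ satisfy $x+c_i=y+c_i$ for $i=1,2$, and put $\zeta=\xi-\eta$. Then $f+\partial\zeta=g$, and $\|\zeta\|\in\id{\pi(x+c_i)}$ for $i=1,2$. Let $\zeta^\pm$ be the positive and negative parts of $\zeta$, and put
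\[
h=\sum_\phi(\zeta^+_\phi+\phi_*\zeta^-_\phi),\qquad z=(h,0).
\]
The moves take $(h,\zeta)$ to $(h+\partial\zeta,0)$. Adding $(f,\eta)$ shows that $x+z=y+z$.

Since $\pi(z)=\|\zeta\|$, both $z$ and $y$ lie in
\[
\id{x+c_1}\cap\id{x+c_2}=\id x+(\id{c_1}\cap\id{c_2}).
\]
Similarly, $x\in\id y+(\id{c_1}\cap\id{c_2})$. So there is $c\in\id{c_1}\cap\id{c_2}$ with $z\in\id{x+c}=\id{y+c}$. By \eqref{sep1}, $x+c=y+c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $M\ne0$. Let $\pi:N\to M$ be as in Lemma~\ref{cover}, and choose $\tilde u\in N$ with $\pi(\tilde u)=u$. Then $\tilde u$ is an order-unit of $N$.

We construct countable finitary algebras $k=R_0\to R_1\to\cdots$ and compatible homomorphisms $\mu_n:\V(R_n)\to N$ with $\mu_n([R_n])=\tilde u$. In particular, each $R_n$ is nonzero. Each step is of one of the following three kinds.

\begin{enumerate}[\upshape(a)]
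\item Given $x\in N$, write $x+x'=r\tilde u$ with $r\ge1$. Adjoin a universal idempotent $r\times r$ matrix. The new algebra is finitary by Lemma~\ref{closure}. By Theorem~\ref{bergman}(i), we can extend $\mu_n$ by sending the two new generators to $x$ and $x'$.

\medskip

\item Given nonzero $P,Q\in\V(R_n)$ with $\mu_n(P)=\mu_n(Q)$, represent them by idempotent matrices $\varepsilon,\varepsilon'$ of the same size. Adjoin a matrix $z$ of free variables, and universally invert $\varepsilon'z\varepsilon$ as a map from the image of $\varepsilon$ to the image of $\varepsilon'$. The resulting algebra $R_{n+1}$ is finitary by Lemma~\ref{closure}, and $P$ and $Q$ become isomorphic over it. There is a homomorphism over $R_n$ from $R_{n+1}$ to the algebra $R'$ of Theorem~\ref{bergman}(ii), sending $z$ to the matrix of the universal isomorphism. Since $\mu_n$ extends to $\V(R')$, it extends to $\V(R_{n+1})$.

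\medskip

\item Given $a\in R_n$ with $a^2\ne a$, let $R_{n+1}$ be the algebra defined by \eqref{CK}. By Theorems~\ref{step} and~\ref{extension}, $R_{n+1}$ is finitary and $\mu_n$ extends to $\V(R_{n+1})$.
\end{enumerate}

All the sets involved are countable. We can therefore arrange the steps so that (a) is carried out for every $x\in N$, and so that every element of every $R_n$, and every pair in $\V(R_n)$ with equal values, is considered at some later stage. If the element has become idempotent by that stage, or one of the two modules has become zero, we do nothing.

Let $E'=\varinjlim R_n$, and let $\mu:\V(E')\to N$ be the limit of the $\mu_n$. By (c), $E'$ is an exchange ring. By (a), $\mu$ is surjective. By (b), $\mu$ is injective on the nonzero elements of $\V(E')$.

Let $F$ be the ideal of $\V(E')$ consisting of the modules whose value is a unit, and put $E=E'/I_F$. This is a countable exchange $k$-algebra. By \eqref{quot}, $\pi\mu$ induces a surjection $\V(E)\cong\V(E')/F\to M$ that sends $[E]$ to $u$.

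To see that this map is injective, suppose that $\pi\mu(P)=\pi\mu(Q)$. If the common value is $0$, then $P$ and $Q$ lie in $F$. Otherwise both are nonzero, and $\mu(P)=\mu(Q\oplus W)$ for some $W\in F$, so that $P\cong Q\oplus W$. In either case $P$ and $Q$ agree in $\V(E')/F$.
\end{proof}

Recall from \cite{AGOP} that a ring $R$ is called \emph{separative} if $\V(R)$ is separative. Combining Theorem~\ref{main} with \cite[Corollary~1.3]{AGOP} gives the following characterisation.

\begin{cor}
A countable monoid is isomorphic to $\V(E)$ for some separative exchange ring $E$ if and only if it is a separative conical refinement monoid with an order-unit.
\end{cor}

\begin{rmk}
The finiteness of $k$ is used to make the monoids $\V(R_n)$ finitely generated, and to keep the number of steps countable. Countability of $M$ is used in Lemma~\ref{cover} and in arranging the steps. Separativity is used throughout Section~\ref{sec:graded}, so the argument does not extend as it stands to non-separative monoids.
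\end{rmk}

The order-unit can be dispensed with by passing to ideals. For an ideal $I$ of a ring $E$, let $\V(I)$ be the monoid of those $P\in\V(E)$ with $PI=P$.

\begin{cor}
Let $M$ be a countable separative conical refinement monoid, and let $k$ be a finite field. Then $M\cong\V(I)$ for an ideal $I$ of a countable separative exchange $k$-algebra.
\end{cor}

\begin{proof}
Adjoin an absorbing element $\infty$ to $M$. The result is a countable separative conical refinement monoid with order-unit $\infty$, and it contains $M$ as an ideal. Realise it as $\V(E)$ by Theorem~\ref{main}, and take $I=I_M$.
\end{proof}

\end{document}
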